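\documentclass{amsart}
\usepackage{amsmath,amssymb}

\title{The stable classification of manifolds of positive Ricci curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\swapnumbers
\newtheorem{prop}{Proposition}[subsection]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{lem}[prop]{Lemma}
\newtheorem*{uthm}{Theorem}
\newtheorem*{ucor}{Corollary}
\newtheorem*{ulem}{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}

\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\newcommand{\II}{\mathrm{II}}
\newcommand{\R}{\mathbb R}
\newcommand{\CP}{\mathbb{CP}}

\begin{document}

\begin{abstract}
We determine which closed manifolds admit a metric of positive Ricci curvature after multiplication with a sphere: exactly those with finite fundamental group. The dimension of the sphere is bounded in terms of the dimension and the fundamental group of the manifold alone, and for a simply connected $n$-manifold $S^{2n-1}$ suffices. The proof rests on a method for removing arbitrary handles of index at least three from a Ricci positive manifold. We then prove a surgery theorem for positive Bakry--\'Emery Ricci curvature. Combined with twisted cobordism, it shows that this condition can be satisfied on every closed simply connected manifold of dimension at least five, and on every closed manifold of large dimension with a given finite fundamental group. An entropy argument shows that this dimension has to depend on the group.
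\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Which closed manifolds carry a metric of positive curvature? For scalar curvature this question can be attacked by algebraic topology, thanks to the following result \cite{GL,SY}.

\begin{uthm}[Gromov--Lawson, Schoen--Yau]
The class of closed manifolds admitting positive scalar curvature is closed under surgeries of codimension at least three.
\end{uthm}

As a consequence, the answer for a manifold of dimension $n\geq5$ depends only on its class in the cobordism group $\Omega^{(\pi,u)}_n$ of its normal $1$-type. Hebestreit and Joachim \cite{HJ} describe this group as twisted spin cobordism when the universal cover is spin, and develop the homotopy theory needed to analyse it. For simply connected manifolds the classification was completed by Stolz \cite{St}. For spin manifolds with arbitrary fundamental group there is now a stable classification: Ma, Wang, Xie, Yu and Zhu \cite{MWXYZ} determine which of them admit positive scalar curvature after multiplication with copies of a Bott manifold.

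For Ricci curvature, the next stronger notion, there has been no comparable theory. Myers' theorem forces the fundamental group to be finite, and for simply connected manifolds all known obstructions are obstructions to positive scalar curvature. Examples come from symmetry, from K\"ahler and Sasakian geometry, from bundles \cite{Na}, and from the surgery constructions of Sha and Yang, Perelman, Wraith, Burdick and Reiser \cite{ShY,Pe,Wr,Bu,Re}. These surgeries require the metric to have a special form near the sphere involved, and so do not apply to a general handle decomposition.

Our main result is the stable classification for Ricci curvature, with stabilisation by a single sphere. It says that Myers' obstruction is the only one.

\begin{uthm}[\ref{stable}]
Let $M$ be a closed connected manifold of dimension $n\geq3$.
\begin{enumerate}
\item[i)] If $M$ is simply connected, then $M\times S^k$ admits a metric of positive Ricci curvature for every $k\geq 2n-1$.
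\item[ii)] If $\pi_1M$ is a finite subgroup of $O(d)$, $d\geq 2$, the same holds for every $k\geq dn+\binom d2-1$.
\end{enumerate}
In particular, $M\times S^k$ admits positive Ricci curvature for some $k$ if and only if $\pi_1M$ is finite.
\end{uthm}

The bounds do not involve the topology of $M$ beyond its fundamental group. Some dependence on that group is unavoidable, by the work of Kapovitch and Wilking \cite{KW} or by Theorem \ref{nogo} below. We deduce the classification from the following construction, which makes no assumption on how the handles are attached.

\begin{uthm}[\ref{handles}]
Let $Y$ be a closed manifold of positive Ricci curvature, and suppose that $Y$ is obtained from a compact manifold $W$ by attaching handles of index at least $3$. Then for every vector bundle $E\to W$ of rank at least $3$ the boundary of the disc bundle $D(E)$ admits a metric of positive Ricci curvature.
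\end{uthm}

Already the case of a round sphere $Y$ shows that, for simply connected manifolds, positive Ricci curvature places essentially no restriction on the homotopy type below the middle dimension.

\begin{ucor}[\ref{types}]
Every finite simply connected complex of dimension $n\geq3$ is a homotopy retract of a closed Ricci positive manifold of dimension $2n+3$, with an $(n+3)$-connected retraction. Every closed manifold of dimension $m\geq 9$ that bounds a simply connected handlebody with handles of index at most $m/3$ admits positive Ricci curvature.
\end{ucor}

The proof treats the radius of the sphere fibres as a weight, so that one is led to the Bakry--\'Emery tensor $\Ric+\nabla^2f$ and its finite-dimensional variants. For this tensor the whole cobordism programme can be carried out. We prove a surgery theorem (\ref{surgery}) and deduce that positivity depends only on the class in $\Omega^{(\pi,u)}_n$ (\ref{bordism}). In contrast to the case of scalar curvature, every class turns out to be positive in the following situations.

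\begin{uthm}[\ref{weighted}]
A closed connected $n$-manifold $M$ admits a metric and a function $f$ with $\Ric+\nabla^2f>0$ if it is simply connected and $n\geq5$, or if $\pi=\pi_1M$ is finite and $n\geq(2|\pi|+1)^2+6$.
\end{uthm}

This applies to Hitchin's exotic spheres \cite{Hi}, which do not even admit positive scalar curvature. Thus positive Bakry--\'Emery Ricci curvature does not imply the existence of a metric of positive Ricci curvature, which answers a question of Wei and Wylie \cite{WW} in the negative. The lower bound on $n$ has to depend on $\pi$, even though no bound on $f$ is imposed.

\begin{uthm}[\ref{nogo}]
There is a constant $C$ with the following property. If a closed connected $n$-manifold satisfies $\Ric+\nabla^2f>0$ and its fundamental group is non-trivial, then that group has a non-trivial irreducible complex representation of dimension at most $e^{Cn^2}$.
\end{uthm}

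The closest earlier work known to us is that of Reiser and Tripaldi \cite{RT}. They construct positive Bakry--\'Emery Ricci curvature on certain connected sums, and on surgeries under a roundness assumption. They conclude that closed simply connected spin $5$-manifolds admit it, and hence become Ricci positive after multiplication with a sphere. The relation between weights and sphere factors is explained in \cite{Lo}, and stabilisation results for bundles over almost non-negatively curved bases appear in \cite{BW}.

Several of our tools are borrowed. The superharmonic conformal factor in Section 3 goes back to \cite{SY}, and the idea of paying for a change of topology with the curvature of a small sphere factor to \cite{ShY}. Constructions of this kind around points appear in \cite{Pe,HNW,RT}. Changing a cross-section with the help of a steep warping function, as in Section 5, is an idea used in \cite{BW,BNS}. What is new is that we remove submanifolds with arbitrary topology and geometry, relative to a convex boundary, using a weight of any prescribed dimension. Attaching a handle requires shrinking its attaching sphere, at a cost that depends on that sphere. Removing a handle requires no such step, and this is why our bounds are uniform.

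We do not decide the unstable question whether every simply connected manifold of positive scalar curvature admits positive Ricci curvature. We also do not know whether the bound on $k$ can be made independent of $n$.

\subsection*{Organisation of the paper}
Section 2 shows how a weighted manifold with convex boundary gives rise to closed Ricci positive manifolds. Section 3 contains the removal of submanifolds, and Section 4 the stable classification. In Section 5 we prove the surgery theorem and apply twisted cobordism. The obstruction for large groups is established in Section 6. An appendix supplies a proof of a known gluing lemma, which is needed only in Section 5.

\section{The relation of positive Ricci curvature to convexity}

\subsection{Weights.}
All manifolds are smooth and, unless stated otherwise, compact. We write $\Delta=\tr\nabla^2$. For a Riemannian manifold $(W,g)$, a smooth function $f$ and $l\in(0,\infty]$ put
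\[
\Ric_l(g,f)=\Ric+\nabla^2f-\tfrac1l\,df\otimes df .
\]
If $l$ is finite and $\varphi=e^{-f/l}$, then $\Ric_l=\Ric-l\,\nabla^2\varphi/\varphi$. The second fundamental form of the boundary is $\II(X,X')=g(\nabla_X\nu,X')$, with $\nu$ the outward unit normal. The boundary is \emph{strictly convex} if $\II>0$.

\begin{defi}
We call $(W,g,f)$ \emph{$l$-positive} if $\Ric_l(g,f)>0$, and \emph{$l$-convex} if in addition its boundary is strictly convex. A manifold is called $l$-positive or $l$-convex if it admits such a pair $(g,f)$.
\end{defi}

No condition is imposed on $f$ along the boundary. A closed manifold of positive Ricci curvature is $l$-convex for every $l$.

\subsection{Two operations on the boundary.}
Let $\Theta$ be the convolution of $-|t|$ with an even smooth probability density that is positive exactly on $(-1,1)$, and put $\theta(t)=\varepsilon\,\Theta(t/\varepsilon)$. Then $\theta$ is even and concave, and equals $-|t|$ for $|t|\geq\varepsilon$. For every $\eta>0$ there is $c_\eta>0$, independent of $\varepsilon$, such that
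\begin{equation}\label{theta}
1-|\theta'|\geq\eta\quad\Longrightarrow\quad-\theta''\geq c_\eta/\varepsilon .
\end{equation}

\begin{lem}\label{flatten}
Let $(W,g,f)$ be $l$-convex. There is a metric $\tilde g$ such that $(W,\tilde g,f)$ is $l$-positive and $\tilde g$ extends by reflection to a smooth metric on the double $DW$. Moreover, on a collar the distance $s$ to the boundary satisfies, with respect to $\tilde g$ and for some $c>0$,
\[
\Ric\geq c\,\tilde g,\qquad \nabla^2s\leq0,\qquad -\Delta s\geq cs .
\]
\end{lem}

\begin{proof}
Near the boundary write $g=dt^2+g_t$ with $t\leq0$. The tensor $\kappa=\frac12\partial_tg_t$ is positive definite for $t$ near $0$. Put $\tilde g=dt^2+g_{\theta(t)}$. This agrees with $g$ for $t\leq-\varepsilon$ and is even in $t$, so it doubles smoothly.

For a metric $dt^2+g_t$, the only terms of $\Ric_l$ that contain second $t$-derivatives of the metric are $-\frac12\ddot g_t-\frac12\tr(\ddot g_t)\,dt^2$. Hence for $-\varepsilon\leq t\leq0$
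\[
\Ric_l(\tilde g,f)=\Ric_l(g,f)-\theta''\,\big(\kappa+\tr(\kappa)\,dt^2\big)+O(1-\theta')+O(\varepsilon),
\]
with constants independent of $\varepsilon$. The second term on the right is non-negative. For small $\eta$ and $\varepsilon$ the first term dominates the errors where $1-\theta'\leq\eta$. By \eqref{theta} the second term dominates them elsewhere, once $\varepsilon$ is small enough.

On the collar $s=-t\leq\varepsilon/2$ the same formula shows that $\Ric(\tilde g)$ is positive. There $\nabla^2s=-\theta'\kappa$, and $\theta'$ is bounded below by a positive multiple of $s$.
\end{proof}

\begin{lem}\label{corners}
Let $(W,g,f)$ be an $l$-positive manifold with corners whose boundary consists of two transverse faces, possibly empty. If one face is totally geodesic and the other is strictly convex, then the manifold obtained by rounding the corners is $l$-convex.
\end{lem}

\begin{proof}
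Let $b_1,b_2\leq0$ be defining functions of the two faces, the first being the totally geodesic one. Replacing $g$ by $e^{2\varepsilon b_1}g$ makes the first face strictly convex. For small $\varepsilon$ it preserves the other two conditions, which are open.

For large $A$ the function $e^{Ab_i}-1$ has positive definite Hessian near the $i$-th face. Let $b$ be a regularised maximum of these two functions, equal to their maximum unless they are very close. Since a regularised maximum is convex and non-decreasing in its arguments, $b$ has positive definite Hessian along its zero set. There $db\neq0$ by transversality. Thus $\{b\leq0\}$ is a rounding of $W$ with strictly convex boundary.
\end{proof}

\subsection{From convex manifolds to closed ones.}

\begin{prop}\label{close}
Let $l\geq2$ be an integer, let $W$ be $l$-convex, and let $E\to W$ be a vector bundle of rank $l+1$. Then $\partial D(E)$ admits a metric of positive Ricci curvature.
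\end{prop}

\begin{proof}
Let $g$ be the metric from Lemma \ref{flatten} and put $\varphi=e^{-f/l}$. Choose a metric connection on $E$ that is pulled back from $\partial W$ over the collar, and let $\Omega$ be its curvature.

For a function $0<\phi\leq1$ on the interior of $W$, consider the connection metric $g+\phi^2g_{S^l}$ on the sphere bundle $S(E)$. For a trivial connection its Ricci tensor is block diagonal, with horizontal block and vertical eigenvalue
\begin{equation}\label{blocks}
\Ric-l\,\frac{\nabla^2\phi}{\phi}\qquad\text{and}\qquad(l-1)\frac{1-|\nabla\phi|^2}{\phi^2}-\frac{\Delta\phi}{\phi}.
\end{equation}
In general O'Neill's formulae \cite[9.36]{Be} show that it differs from this by a tensor of norm at most
\begin{equation}\label{twist}
C\big(\phi+|\Omega(\nabla\phi,\cdot)|\big),
\end{equation}
where $C$ depends only on $g$ and the connection.

Fix a smooth concave function $h$ on $[0,\infty)$ with $h(x)=x$ for $x\leq\frac12$ and $h(x)=1$ for $x\geq2$. For small $\delta>0$ put $\phi=\delta\varphi\,h(s/\delta\varphi)$ on the collar and $\phi=\delta\varphi$ elsewhere. Near the boundary $\phi=s$. The manifold $\partial D(E)$ is obtained from $S(E)$ by collapsing the fibres over $\partial W$. Near the collapsed locus our metric is $ds^2+s^2g_{S^l}$ in the fibres of $E|_{\partial W}$, together with a base metric that is smooth and even in $s$. It is therefore a smooth metric on $\partial D(E)$.

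The function $(a,b)\mapsto a\,h(b/a)$ is concave and homogeneous of degree one. Its partial derivatives $m_1=h-xh'$ and $m_2=h'$, where $x=b/a$, are non-negative. They satisfy $m_1+m_2=h+(1-x)h'\leq1$, since $h\leq\min(x,1)$ and $0\leq h'\leq1$. Therefore
\begin{gather*}
\phi=m_1\delta\varphi+m_2s,\qquad\nabla\phi=m_1\delta\nabla\varphi+m_2\nabla s,\\
\nabla^2\phi\leq m_1\delta\,\nabla^2\varphi+m_2\nabla^2s ,
\end{gather*}
and $m_2=0$ outside the collar. In what follows $c$ and $C$ are positive constants independent of $\delta$. By $l$-positivity and Lemma \ref{flatten},
\[
\phi\Ric-l\nabla^2\phi\geq m_1\delta\,(\varphi\Ric-l\nabla^2\varphi)+m_2\,(s\Ric-l\nabla^2s)\geq c\,\phi\,g .
\]
For small $\delta$ we have $|\nabla\phi|\leq m_1/2+m_2\leq1-m_1/2$. As $l\geq 2$ and $\phi\leq C\delta$, it follows that
\[
(l-1)\frac{1-|\nabla\phi|^2}{\phi}-\Delta\phi\geq\frac{m_1}{2\phi}-Cm_1\delta+c\,m_2s\geq c\,\phi .
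\]
So both expressions in \eqref{blocks} are bounded below by $c$. Since $\Omega(\nabla s,\cdot)=0$, the error \eqref{twist} is $O(\delta)$. For small $\delta$ the Ricci curvature is thus at least $c/2$ on a dense subset of $\partial D(E)$, and hence everywhere.
\end{proof}

\section{Removing submanifolds}

Throughout this section we fix $l\in(0,\infty]$ and integers $p\geq0$, $q\geq3$, and put
\[
N=p+q,\qquad \Lambda=(N-2)+\frac{(N-2)^2}{l},\qquad\beta=\frac1{2\Lambda}.
\]
We want to make the boundary of a thin tube strictly convex as seen from the outside. So all directions, including those of the normal spheres, have to expand as one moves into the tube. A conformal change will first produce a large amount of positive curvature near the core. We then spend it in a model that does not see the geometry of the core.

\subsection{The model.}
Write the points of $\R^p\times\R^q$ as $(x,y)$ and put $r=|y|$.

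\begin{lem}\label{model}
There are $r_1\in(0,1)$ and smooth functions $\psi>0$, $\chi>0$ and $F$ of $r\in[r_1,\infty)$ such that the metric $\chi^2dx^2+(\psi/r)^2dy^2$ and the weight $F$ on $\{r\geq r_1\}$ have the following properties.
\begin{enumerate}
\item[i)] They satisfy $\Ric_l>0$, and the boundary $\{r=r_1\}$ is strictly convex.
\item[ii)] For $r\geq1$ we have $\chi=\psi/r=r^{-\beta}$ and $F=-(N-2)\beta\log r$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $\sigma=-\log r$ and let a prime denote the derivative in $\sigma$. The metric is $\psi^2(d\sigma^2+g_{S^{q-1}})+\chi^2dx^2$. We describe it by
\[
c=-\psi'/\psi,\qquad b=\chi'/\chi,\qquad m=F'-pb .
\]
The formulae for a doubly warped product with arc length $dt=\psi\,d\sigma$ show that $\Ric_l$ is diagonal. Multiplied by $\psi^2$, its eigenvalues in the spherical directions, the $x$-directions and the radial direction are
\begin{align*}
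E_1&=c'+(q-2)(1-c^2)-mc,\\
E_2&=-b'+b\,\big((q-2)c+m\big),\\
E_3&=(q-1)c'+m'+Q,\qquad\text{where } Q=mc-pb^2-(m+pb)^2/l .
\end{align*}
The boundary $\{\sigma=\sigma_1\}$ is strictly convex if $c<0<b$ there.

Condition ii) corresponds to the constant functions
\[
(c_0,b_0,m_0)=\big(1-\beta,\ \beta,\ (q-2)\beta\big).
\]
For these $E_1=E_2=(q-2)\beta$ and $E_3=\beta(q-2-\Lambda\beta)=\beta(q-\frac52)$, and all three are positive. We use them for $\sigma\leq0$ and continue in two steps.

For $0<\lambda\leq1$ the constant functions $\lambda(c_0,b_0,m_0)$ also have $E_i>0$. Indeed $E_1$ grows as $\lambda$ decreases, while $E_2$ and $E_3$ are multiplied by $\lambda^2$. By letting $\lambda$ decrease sufficiently slowly we can therefore pass to the constant functions $\lambda_0(c_0,b_0,m_0)$, with $\lambda_0$ as small as we like, keeping $E_i>0$.

From there on we keep $b$ constant and solve $c'=-w$, $m'=qw$ until $c=-\lambda_0c_0$. Here $w$ is a smooth function that rises from $0$ to $\frac12$ and then remains constant. Throughout this step $c$, $b$ and $m$ are $O(\lambda_0)$, so $E_1\geq\frac12-O(\lambda_0^2)$. Since $m=\lambda_0m_0+q(\lambda_0c_0-c)$ and $c\leq\lambda_0c_0$, we have
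\[
(q-2)c+m=\lambda_0m_0+q\lambda_0c_0-2c>0 ,
\]
so $E_2>0$. Finally $E_3=w+Q$. The quantity $Q$ is positive at the start, and we let $w$ rise so quickly that $Q$ remains positive until $w=\frac12$. Afterwards $E_3\geq\frac12-O(\lambda_0^2)$. Thus all $E_i$ are positive if $\lambda_0$ is small, and at the end $c<0<b$.
\end{proof}

\subsection{Closed submanifolds.}

\begin{prop}\label{remove}
Let $(Y,g)$ be a closed Riemannian $N$-manifold, $f$ a smooth function, and $A\subseteq Y$ a compact set on which $\Ric_l(g,f)>0$. Let $K\subset Y$ be a closed submanifold of codimension $q\geq3$.

Then there are an open tubular neighbourhood $U$ of $K$ and a pair $(g',f')$ on $Y\setminus U$ such that $\Ric_l(g',f')>0$ on $A\setminus U$ and the boundary of $Y\setminus U$ is strictly convex. Every isometry of $g$ preserving $K$ also preserves $U$, $g'$ and $f'-f$.
\end{prop}

\begin{proof}
For a function $u$ put $g_1=e^{2u}g$ and $f_1=f+(N-2)u$. We have
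\begin{align*}
\Ric(g_1)&=\Ric(g)-(N-2)(\nabla^2u-du\otimes du)-\big(\Delta u+(N-2)|du|^2\big)g,\\
\nabla^2_{g_1}f_1&=\nabla^2f_1-du\otimes df_1-df_1\otimes du+\langle du,df_1\rangle\,g .
\end{align*}
In the sum the terms containing $\nabla^2u$ cancel, and we obtain
\[
\Ric_l(g_1,f_1)=\Ric_l(g,f)-\Lambda\,du\otimes du-(\Delta u)\,g+O(|du|),
\]
where the last term is linear in $du$ and depends only on $df$, $N$ and $l$. Writing $v=e^{\Lambda u}$ and using $du\otimes du\leq|du|^2g$, we find a constant $C$, independent of $u$, with
\begin{equation}\label{conformal}
\Ric_l(g_1,f_1)\geq\Ric_l(g,f)+\frac{-\Delta v-C|dv|}{\Lambda v}\,g .
\end{equation}

Let $r$ be the distance to $K$. Then
\[
-\Delta r^{-1/2}=\tfrac{2q-5}4\,r^{-5/2}+O(r^{-3/2}).
\]
As $q\geq3$, there is a small $r_0$ such that $-\Delta r^{-1/2}\geq C|dr^{-1/2}|$ for $0<r\leq r_0$. Take $v=1+\varepsilon\,\zeta(r)\,r^{-1/2}$, where the cut-off function $\zeta$ equals $1$ for $r\leq r_0$ and $0$ for $r\geq2r_0$. By \eqref{conformal} we have $\Ric_l(g_1,f_1)>0$ on $A\cap\{0<r\leq r_0\}$. The same holds on $A\cap\{r\geq r_0\}$ if $\varepsilon$ is small. We fix such an $\varepsilon$.

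Near $K$ let $\mathcal N\subseteq TY$ be the distribution tangent to the normal geodesic discs. For a small $\rho>0$ put $U=\{r<\rho r_1\}$ and $\hat r=r/\rho$, with $r_1$ from Lemma \ref{model}. Define $g'$ by multiplying $g_1$ by
\[
\big(\psi(\hat r)\,\hat r^{\beta-1}\big)^2\ \text{ on }\mathcal N\qquad\text{and}\qquad\big(\chi(\hat r)\,\hat r^{\beta}\big)^2\ \text{ on }\mathcal N^\perp ,
\]
and put $f'=f_1+F(\hat r)+(N-2)\beta\log\hat r$. For $r\geq\rho$ nothing is changed.

It remains to consider the shell $r_1\leq\hat r\leq1$. Take Fermi coordinates $(x,y)$ centred at a point of $K$, so that $r=|y|$, and dilate them by $\rho$. As $\rho\to0$ we have the following limits, smoothly on compact subsets of $\{y\neq0\}$ and uniformly in the point of $K$:
\begin{itemize}
\item $\rho^{-2}g$ converges to the Euclidean metric, and $\mathcal N^\perp$ to the $x$-directions;
\item $df$ converges to zero;
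\item $\varepsilon^{-1}\rho^{1/2}v$ converges to $\hat r^{-1/2}$.
\end{itemize}
So, after scaling the metric and adding a constant to the weight, $(g_1,f_1)$ converges to the pair in Lemma \ref{model} ii), and $(g',f')$ converges to the model itself. The inequalities in Lemma \ref{model} i) are strict and unaffected by these normalisations. They therefore hold for $(g',f')$ on the shell when $\rho$ is small.

The last assertion is clear, as $U$, $g'$ and $f'-f$ were constructed from $g$ and $K$ alone.
\end{proof}

\subsection{Submanifolds with boundary.}

\begin{thm}\label{relative}
Let $W$ be $l$-convex and let $D\subset W$ be a compact neat submanifold of codimension at least $3$. Then the complement of an open tubular neighbourhood of $D$, with corners rounded, is $l$-convex.
\end{thm}

\begin{proof}
By Lemma \ref{flatten} we may assume instead that $(W,g,f)$ is $l$-positive and that $g$ extends by reflection to the double $Y=DW$. After an isotopy $D$ is a product in a collar of the boundary, so that its double $K$ is a closed submanifold of $Y$ invariant under the reflection. Extend $f$ smoothly to $Y$ in any way, and apply Proposition \ref{remove} with $A=W$.

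The result is an $l$-positive structure on the manifold with corners $W\setminus U$. Its face $W\cap\partial U$ is strictly convex. Its other face is the fixed set of an isometric reflection of $g'$, and so is totally geodesic and orthogonal to $\partial U$. Now apply Lemma \ref{corners}.
\end{proof}

\section{The stable classification}

\subsection{Removing handles.}

\begin{thm}\label{handles}
Let $Y$ be a closed manifold of positive Ricci curvature that is obtained from a compact manifold $W$ by attaching handles of index at least $3$. Then $W$ is $l$-convex for every $l>0$. For every vector bundle $E\to W$ of rank at least $3$, the manifold $\partial D(E)$ admits a metric of positive Ricci curvature.
\end{thm}

\begin{proof}
The manifold $Y$ is $l$-convex. Detaching a handle of index $\lambda$ amounts to removing a tubular neighbourhood of its cocore, which is a neat disc of codimension $\lambda$. Applying Theorem \ref{relative} once for each handle, in the reverse order of attachment, shows that $W$ is $l$-convex. The second claim follows from Proposition \ref{close}.
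\end{proof}

The hypothesis can be checked homotopically.

\begin{lem}\label{complement}
Let $Y$ be a closed connected manifold of dimension $N\geq6$. Let $W\subset Y$ be a compact submanifold of codimension zero, built from handles of index at most $N-3$. If the inclusion is $2$-connected, then $Y$ is obtained from $W$ by attaching handles of index at least $3$.
\end{lem}

\begin{proof}
Let $P$ be the closure of $Y\setminus W$. Turning the handles of $W$ upside down shows that $\partial W\to W$ and $P\to Y$ are $2$-connected. So all four spaces are connected and have the same fundamental group. Excision in the universal cover gives $H_2(\widetilde P,\widetilde{\partial W})=H_2(\widetilde Y,\widetilde W)=0$. By the Hurewicz theorem $(P,\partial W)$ is $2$-connected.

An $r$-connected cobordism of dimension at least $r+4$ has a handle decomposition without handles of index at most $r$ \cite{Wa2}. Applying this with $r=2$ gives the claim.
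\end{proof}

\subsection{Products with spheres.}

\begin{thm}\label{stable}
Let $M$ be a closed connected manifold of dimension $n\geq3$. Suppose that either
\begin{enumerate}
\item[i)] $M$ is simply connected and $k\geq2n-1$, or
\item[ii)] $\pi=\pi_1M$ is a finite subgroup of $O(d)$ with $d\geq2$, and $k\geq dn+\binom d2-1$.
\end{enumerate}
Then the sphere bundle of every vector bundle $\xi\to M$ of rank $k+1$ admits a metric of positive Ricci curvature. In particular $M\times S^k$ does.
\end{thm}

\begin{proof}
We first find a $2$-connected embedding of $M$ into a closed Ricci positive manifold $Y$ of dimension $N$, with $2n\leq N\leq k+1$. In case i) take a Whitney embedding into $Y=S^{2n}$.

In case ii) consider the Stiefel manifold $V=SO(d+n)/SO(n)$ of $d$-frames in $\R^{d+n}$. It is $(n-1)$-connected and has dimension $N=dn+\binom d2\geq2n+1$. Its normal homogeneous metric has positive Ricci curvature, and $O(d)$ acts on it freely and isometrically. Put $Y=V/\pi$. The map $Y\to B\pi$ has fibre $V$, so the classifying map of $M$ lifts to $Y$. By general position we may take the lift to be an embedding. It is $2$-connected because $\pi_2Y=0$.

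Let $\nu$ be the normal bundle of the embedding and $W=D(\nu)\subset Y$ a tubular neighbourhood. It is built from handles of index at most $n\leq N-3$, so Lemma \ref{complement} applies. We have $\operatorname{rank}\xi-\operatorname{rank}\nu=k+1-N+n\geq n$. By obstruction theory $\xi\cong\nu\oplus E$ for a bundle $E$, of rank at least $n\geq3$. The disc bundle of the pullback of $E$ to $W$ is diffeomorphic to $D(\xi)$. Theorem \ref{handles} now gives the claim.
\end{proof}

Every finite group embeds into some $O(d)$. Together with Myers' theorem this proves the equivalence stated in the introduction.

\begin{cor}\label{types}
\begin{enumerate}
\item[i)] Let $X$ be a finite simply connected complex of dimension at most $n$, where $n\geq3$. There are a closed $(2n+3)$-manifold $M$ of positive Ricci curvature and an $(n+3)$-connected map $M\to X$ with a homotopy section.
\item[ii)] Let $m\geq9$, and let $V$ be a compact simply connected $(m+1)$-manifold built from handles of index at most $m/3$. Then $\partial V$ admits a metric of positive Ricci curvature.
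\end{enumerate}
\end{cor}

\begin{proof}
For i) we may take $X$ to be simplicial and embed it into $S^{2n+1}$. A smooth regular neighbourhood $W$ is built from handles of index at most $n$. By Lemma \ref{complement} and Theorem \ref{handles}, the manifold $M=\partial(W\times D^3)$ admits positive Ricci curvature. The manifold $W\times D^3\simeq X$ is obtained from $M$ by attaching handles of index at least $n+4$, and a copy of $W$ in $W\times S^2\subset M$ gives the section.

For ii) put $n=\lfloor m/3\rfloor$ and let $X\simeq V$ be a finite complex of dimension at most $n$. Choose $W\subset S^{2n+1}$ as above. As $m-2n\geq n$, there is a bundle $E\to W$ of rank $m-2n$ that is stably isomorphic to $TV$. Thickenings of $X$ of dimension at least $2n+1$ are classified by their stable tangent bundles \cite{Wa1}. Hence $V\cong D(E)$, and Theorem \ref{handles} applies.
\end{proof}

\section{Surgery and twisted cobordism}

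In this section $l=\infty$, and \emph{positive} means $\infty$-positive. A closed positive manifold has finite fundamental group \cite{Lo}.

\subsection{The surgery theorem.}
The weighted mean curvature of the boundary is $H_f=\tr\II-\partial_\nu f$. The following is Perelman's gluing lemma \cite{Pe}, in the weighted form found in \cite{RT}. A proof is given in Appendix A.

\begin{lem}\label{glue}
Let two positive weighted manifolds be glued by an isometry of closed boundary components that matches the weights. If $\II_1+\II_2>0$ and $H_{f_1}+H_{f_2}>0$, then the union can be smoothed near the seam to a positive weighted manifold. This can be done equivariantly for a finite group.
\end{lem}

\begin{prop}\label{fill}
Let $W$ be $\infty$-convex, let $Z$ be a point or a closed manifold of positive Ricci curvature, and let $j\geq3$. Then every closed manifold obtained by gluing $P=Z\times D^j$ to $W$ along a diffeomorphism of the boundaries is positive.

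If a finite group acts on $W$ and $Z$ preserving the given data, and the diffeomorphism is equivariant, then the result can be taken invariant.
\end{prop}

\begin{proof}
Let $n=\dim W$. Give $P$ the product metric with a round hemisphere, and perturb it conformally as in Lemma \ref{corners}. We obtain a metric $g_P$ of positive Ricci curvature with strictly convex boundary, whose boundary metric $h$ also has positive Ricci curvature. Identify $\partial P$ with $\Sigma=\partial W$, and let $g_0$ and $f_0$ be the metric and weight that $\Sigma$ inherits from $W$. We connect $W$ to a small copy of $P$ by two cylinders.

Choose $R$ with $R^2h>g_0$, and then $T$ so large that $(R^2h-g_0)/2T<\II_W$. On $\Sigma\times[0,T]$ take the metric and weight
\[
dt^2+g_0+\frac tT\,(R^2h-g_0),\qquad\Big(1-\frac tT\Big)f_0+A(e^t-1).
\]
The function $e^t$ has positive definite Hessian for this metric. So for large $A$ this cylinder is positive, and it satisfies the conditions of Lemma \ref{glue} with $W$ at $t=0$. At $t=T$ the boundary is strictly convex, the metric is $R^2h$, and the weight is constant. Choose $L>0$ with $H_f>-L$ there.

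The second cylinder is $\Sigma\times[0,(R-\rho)/\varepsilon]$, for small $\varepsilon,\rho>0$. Its metric is $dt^2+\psi^2h$ with $\psi=R-\varepsilon t$. Its weight $F(t)$ matches the previous one at $t=0$ and satisfies $\dot F=L+\varepsilon t/R\leq L+1$. Then
\[
\Ric_\infty=\frac\varepsilon R\,dt^2+\Ric(h)-\big((n-2)\varepsilon^2+\varepsilon\psi\dot F\big)h .
\]
This is positive for small $\varepsilon$, independently of $\rho$. At $t=0$ this cylinder has $\II>0$ and $H_f>L$, so it can be glued to the first.

At its other end we attach $(P,\rho^2g_P)$ with a constant weight. The two sums in Lemma \ref{glue} are
\[
\rho\,(\II_P-\varepsilon h)\qquad\text{and}\qquad\frac{\tr\II_P-(n-1)\varepsilon}\rho-\dot F ,
\]
where $\II_P$ refers to $g_P$. Both are positive if first $\varepsilon$ and then $\rho$ is chosen small. All the steps respect a group action.
\end{proof}

\begin{thm}\label{surgery}
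Let $M$ be a closed positive manifold. The result of surgery on any embedding $S^p\times D^q\hookrightarrow M$ with $p\geq2$ and $q\geq3$ is again positive.
\end{thm}

\begin{proof}
By Proposition \ref{remove} the complement of a tubular neighbourhood of the sphere is $\infty$-convex. Apply Proposition \ref{fill} with $Z=S^{q-1}$ and $j=p+1$.
\end{proof}

Call a manifold with boundary \emph{doubly positive} if its double has a positive structure invariant under the reflection. Such a manifold is $\infty$-convex by Lemma \ref{corners}.

\begin{cor}\label{attach}
If an $n$-manifold $W$ is doubly positive, then so is every manifold obtained from it by attaching a handle of index $\lambda$ with $3\leq\lambda\leq n-2$.
\end{cor}

\begin{proof}
The new double arises from $DW$ by equivariant surgery on $S^{\lambda-1}\times D^{n-\lambda+1}$, where the reflection acts on one coordinate of the disc. Both steps in the proof of Theorem \ref{surgery} can be carried out equivariantly.
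\end{proof}

\subsection{From surgery to cobordism.}
We use the language of \cite[Section 2]{HJ} and \cite{Kr}. The normal $1$-type $B\to BO$ of a closed connected manifold is determined by its fundamental group $\pi$ and a twist $u$.
\begin{itemize}
\item If the universal cover is not spin, then $u$ is the class $u_1\in H^1(\pi;\mathbb Z/2)$ that pulls back to the first normal Stiefel--Whitney class.
\item If the universal cover is spin, then $u=(u_1,u_2)$, where $u_2\in H^2(\pi;\mathbb Z/2)$ pulls back to the second normal Stiefel--Whitney class.
\end{itemize}
A manifold has this normal $1$-type precisely if it has a $B$-structure whose map to $B$ is $2$-connected. The cobordism groups of $B$-manifolds are denoted $\Omega_*^{(\pi,u)}$. In the second case they are the twisted spin cobordism groups of $B\pi$ studied in \cite{HJ}. From now on $\pi$ is finite.

\begin{lem}\label{trade}
Let $V$ be a $B$-cobordism of dimension $m$ between $V_0$ and $V_1$, where both maps $V_i\to B$ are $2$-connected. Suppose that $m\geq7$, or that $m=6$ and $\pi$ is trivial. After $B$-surgeries in its interior, $V$ is built on $V_0$ from handles of index $\lambda$ with $3\leq\lambda\leq m-3$.
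\end{lem}

\begin{proof}
As $\pi$ is finite, $B$ is equivalent to a complex with finite skeleta. So surgery below the middle dimension makes $V\to B$ $3$-connected; see \cite[Proposition 4]{Kr}, and \cite[Appendix B]{HJ} for the role of the finiteness condition. Then both pairs $(V,V_i)$ are $2$-connected.

We trade the handles of index at most $2$ for handles of index at most $4$. Dually we trade those of index at least $m-2$ for handles of index at least $m-4$ \cite{Wa2}. This proves the claim for $m\geq7$. If $m=6$ and $\pi$ is trivial, then $H_*(V,V_0)$ is free and concentrated in degree $3$ by duality. The claim then follows from Smale's theorem on minimal handle decompositions \cite{Sm}.
\end{proof}

\begin{thm}\label{bordism}
Let $n\geq6$, or let $n=5$ and $\pi$ be trivial. Let $M_0$ and $M_1$ be closed $n$-manifolds with $2$-connected $B$-structures that represent the same class in $\Omega^{(\pi,u)}_n$. If $M_0$ is positive, then so is $M_1$.
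\end{thm}

\begin{proof}
By Lemma \ref{trade}, $M_1$ arises from $M_0$ by surgeries on spheres of dimension $p$ with $2\leq p\leq n-3$. Apply Theorem \ref{surgery}.
\end{proof}

\subsection{Representing the cobordism classes.}

\begin{lem}\label{seed}
Every normal $1$-type with finite fundamental group $\pi$ is that of a closed Ricci positive manifold $Z$ of dimension at most $(2|\pi|+1)^2+3$.
\end{lem}

\begin{proof}
Suppose first that $u=(u_1,u_2)$. Let $\tilde\pi$ be the central extension of $\pi$ by $\{\pm1\}$ with class $v=u_2+u_1^2$, and put $Q=(\tilde\pi\times SU(2))/\{\pm1\}$. Induce the sign character of $\{\pm1\}$ to $\tilde\pi$ and tensor with the standard representation of $SU(2)$. This gives a faithful unitary representation of $Q$ of dimension $2|\pi|$, and hence an embedding of $Q$ into $SU(e)$ with $e=2|\pi|+1$.

The normal homogeneous space $X=SU(e)/SU(2)$ is $2$-connected and has positive Ricci curvature. The group $\pi=Q/SU(2)$ acts on it freely and isometrically. The stable normal bundle of $X/\pi=SU(e)/Q$ is associated with the adjoint representation $Q\to SO(3)$. The pullback of $SU(2)\to SO(3)$ to $Q$ is $\tilde\pi\times SU(2)\to Q$, which is also the pullback of $\tilde\pi\to\pi$. So this bundle has $w_1=0$ and $w_2=v$.

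Let $\pi$ act on $S^3$ through $u_1$ by a reflection, and put $Z=(X\times S^3)/\pi$. Its total normal Stiefel--Whitney class is
\[
(1+v+\dots)(1+u_1)^{-1}=1+u_1+u_2+\dots,
\]
as required, and $\dim Z=e^2-1$.

If the universal cover is not to be spin, carry out this construction with any $u_2$ and multiply by $\CP^2$.
\end{proof}

\begin{thm}\label{weighted}
Let $M$ be a closed connected $n$-manifold. Suppose that $M$ is simply connected and $n\geq5$, or that $\pi=\pi_1M$ is finite and $n\geq(2|\pi|+1)^2+6$. Then $M$ admits a metric and a function $f$ with $\Ric+\nabla^2f>0$.
\end{thm}

\begin{proof}
Give $M$ a $2$-connected structure over its normal $1$-type $B$. By Theorem \ref{bordism} it suffices to find a positive manifold with a $2$-connected $B$-structure in the same cobordism class.

For $n=5,6$ we have $\Omega_n^{Spin}=0$, $\Omega_6^{SO}=0$ and $\Omega_5^{SO}=\mathbb Z/2$. In the spin case we use $S^n$. In the other case we use $\CP^2\times S^2$, the non-trivial $S^3$-bundle over $S^2$, or $SU(3)/SO(3)$, which generates $\Omega_5^{SO}$. All of these have positive Ricci curvature.

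Let $n\geq7$. Choose $Z$ with a $2$-connected $B$-structure and $j=n-\dim Z\geq3$. If $\pi$ is trivial we take a point or $\CP^2$, and otherwise the manifold from Lemma \ref{seed}. Consider
\[
M\sqcup\big(Z\times S^{j-1}\times[0,1]\big)
\]
as a $B$-cobordism from $Z\times S^{j-1}$ to itself. By Lemma \ref{trade}, surgeries in the interior turn it into a cobordism $V$ with handles of index between $3$ and $n-3$. Put
\[
M'=(Z\times D^j)\cup V\cup(Z\times D^j).
\]
This is $B$-cobordant to $M\sqcup(Z\times S^j)$, and hence to $M$. It arises from $Z\times D^j$ by attaching handles of index at least $3$, so $M'\to B$ is $2$-connected.

The manifold $Z\times D^j$ is doubly positive. By Corollary \ref{attach} so is $(Z\times D^j)\cup V$, which is therefore $\infty$-convex. Proposition \ref{fill} shows that $M'$ is positive.
\end{proof}

\section{An obstruction for large fundamental groups}

The restrictions on fundamental groups in \cite{KW} use volume comparison, which is not available for $\Ric_\infty$ without a bound on the weight. We use the entropy of the heat kernel instead.

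\subsection{Entropy on finite groups.}
Let $G$ be a finite group with its uniform probability measure. For a probability density $\rho$ on $G$ put $e(\rho)=\int\rho\log\rho\geq0$. The function $e$ is convex, so $e(\rho*\rho')\leq\min\big(e(\rho),e(\rho')\big)$.

Suppose that all non-trivial irreducible representations of $G$ have dimension at least $D$. Then the Plancherel formula gives
\[
\|\rho*\rho'-1\|_2\leq D^{-1/2}\|\rho\|_2\|\rho'\|_2 ,
\]
see \cite{Go,BNP}. We need a version for entropy.

\begin{lem}\label{mix}
If $D\geq2$, then
\[
e(\rho*\rho')\leq\frac4{\sqrt D}+\frac{8\,(e(\rho)+1)(e(\rho')+1)}{\log D}.
\]
\end{lem}

\begin{proof}
Put $L=D^{1/4}$. Write $\rho=(1-\eta)\alpha+\eta\omega$ with probability densities $\alpha$ and $\omega$, where $(1-\eta)\alpha$ is the restriction of $\rho$ to $\{\rho\leq L\}$. Decompose $\rho'$ in the same way. Since $x\log x\geq-1$, we have
\[
\eta\leq4\,(e(\rho)+1)/\log D\qquad\text{and}\qquad(1-\eta)\,e(\alpha)\leq e(\rho)+1 ,
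\]
and likewise for $\rho'$. If $\eta$ or $\eta'$ exceeds $\frac12$, the claim follows from $e(\rho*\rho')\leq\min(e(\rho),e(\rho'))$.

Otherwise $\alpha,\alpha'\leq2L$, and so $e(\alpha*\alpha')\leq\|\alpha*\alpha'-1\|_2^2\leq4L^2/D$. By convexity
\[
e(\rho*\rho')\leq e(\alpha*\alpha')+\eta'(1-\eta)\,e(\alpha)+\eta\,e(\rho'),
\]
which gives the claim.
\end{proof}

\subsection{The heat kernel.}

\begin{thm}\label{nogo}
There is a constant $C$ such that the following holds. Let $M$ be a closed connected $n$-manifold with $\Ric+\nabla^2f>0$, and suppose that $G=\pi_1M$ is non-trivial. Then $G$ has a non-trivial irreducible complex representation of dimension at most $e^{Cn^2}$.
\end{thm}

\begin{proof}
Let $\mu$ and $\tilde\mu$ be the probability measures proportional to $e^{-f}d\mathrm{vol}$ on $M$ and on its compact universal cover $\widetilde M$. Let $p_t$ and $\tilde p_t$ be the heat kernels of $\Delta_f=\Delta-\nabla f\cdot\nabla$ with respect to these measures, and let $P_t$ denote the semigroups.

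Choose a measurable section $x\mapsto\tilde x$ of the covering. For $x,y\in M$ the function
\[
\rho_t(x,y)\colon\gamma\longmapsto\tilde p_t(\tilde x,\gamma\tilde y)/p_t(x,y)
\]
is a probability density on $G$. The semigroup law becomes
\begin{equation}\label{chapman}
p_{t+s}(x,z)\,\rho_{t+s}(x,z)=\int p_t(x,y)\,p_s(y,z)\;\rho_t(x,y)*\rho_s(y,z)\,d\mu(y).
\end{equation}
Put
\begin{align*}
J_t(x)&=\int p_t(x,y)\,e\big(\rho_t(x,y)\big)\,d\mu(y)\\
&=\int(\tilde p_t\log\tilde p_t)(\tilde x,\cdot)\,d\tilde\mu-\int(p_t\log p_t)(x,\cdot)\,d\mu .
\end{align*}
By \eqref{chapman} and convexity, $J_t(x)$ is non-increasing in $t$. It tends uniformly to $\log|G|$ as $t\to0$ and to $0$ as $t\to\infty$.

We first show that it decreases slowly. As $\Ric_\infty\geq0$, the reverse Poincar\'e inequality
\[
2t\,|\nabla P_th|^2\leq P_t(h^2)-(P_th)^2
\]
holds on $\widetilde M$ \cite[Theorem 4.7.2]{BGL}. Apply it at $\tilde x$ to $h=\partial_v\log\tilde p_t(\tilde x,\cdot)$, where $v$ is a unit vector at $\tilde x$. Then $P_th(\tilde x)=0$ and $\partial_vP_th(\tilde x)=P_t(h^2)(\tilde x)$, so $P_t(h^2)(\tilde x)\leq1/2t$. Summing over an orthonormal basis, and using $(\partial_t-\Delta_f)(p\log p)=-|\nabla p|^2/p$ in the first variable, we get $(\partial_t-\Delta_f)J\geq-n/2t$. With $c=\frac n2\log3$ the maximum principle gives
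\begin{equation}\label{slow}
J_{t+s}\geq P_sJ_t-c\qquad\text{for }0\leq s\leq2t .
\end{equation}

Let $D$ be the least dimension of a non-trivial irreducible representation, and put $A=3c+2$. If $D=1$ or $\log|G|\leq A$, there is nothing to prove. Otherwise choose $t$ and $x$ with $J_{2t}(x)=\min J_{2t}=A$. Then $J_t\geq A$ everywhere and $J_{3t}(x)\leq A$. So \eqref{slow} yields
\[
P_tJ_t(x)\leq A+c,\qquad P_{2t}J_t(x)\leq A+c,\qquad J_{3t}(x)\geq A-c .
\]

Let $X_0=x,X_1,X_2,X_3$ be the Markov chain on $M$ with transition density $p_t$, and put $\rho_i=\rho_t(X_{i-1},X_i)$. By \eqref{chapman} and convexity,
\[
J_{3t}(x)\leq\mathbb E\,e(\rho_1*\rho_2*\rho_3)\leq\mathbb E\,e(\rho_2*\rho_3).
\]
We have $\mathbb E\,e(\rho_2)=P_tJ_t(x)\leq A+c$. The conditional expectation of $e(\rho_3)$ given $X_1$ and $X_2$ is $\Xi=J_t(X_2)$, which satisfies $\Xi\geq A$ and $\mathbb E\,\Xi\leq A+c$.

On the event $\Xi>2A$ we use $e(\rho_2*\rho_3)\leq e(\rho_3)$. This event contributes at most $\mathbb E[\Xi;\,\Xi>2A]\leq2\,\mathbb E[\Xi-A]\leq2c$. On its complement we use Lemma \ref{mix}. Altogether
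\[
A-c\leq2c+\frac4{\sqrt D}+\frac{8\,(A+c+1)(2A+1)}{\log D}.
\]
Since $A-3c=2$, either $D\leq16$ or $\log D\leq8(4c+3)(6c+5)$.
\end{proof}

For $m\geq6$ the smallest non-trivial irreducible representation of the alternating group $A_m$ has dimension $m-1$. So in a fixed dimension only finitely many alternating groups occur as fundamental groups of positive manifolds. Neither the bound on $k$ in Theorem \ref{stable} nor the bound on $n$ in Theorem \ref{weighted} can therefore be made independent of the group.

\appendix

\section{A proof of the gluing lemma}

\begin{proof}[Proof of Lemma \ref{glue}]
Use normal geodesic coordinates on both sides of the seam, with the first manifold given by $t\leq0$. The glued metric is $dt^2+g_t$, and both $g_t$ and the weight $f$ are continuous and smooth on either side. Put
\[
a=\II_1+\II_2,\qquad b=\tfrac12(\partial_{\nu_1}f_1+\partial_{\nu_2}f_2).
\]
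Then $g_t=\bar g_t-|t|\,a$ and $f=\bar f-|t|\,b$, where $\bar g$ and $\bar f$ are piecewise smooth and $C^1$ across $t=0$.

Replace $-|t|$ in these expressions by the function $\theta$ from Section 2. As in Lemma \ref{flatten}, on either side of the seam this changes $\Ric_\infty$ by
\[
-\tfrac12\,\theta''\,\big(a+(\tr a-2b)\,dt^2\big)+O(1-|\theta'|)+O(\varepsilon).
\]
Now $\tr a-2b=H_{f_1}+H_{f_2}$ on the seam, so the tensor in brackets is positive definite near it. By \eqref{theta} the new pair is uniformly positive on both sides when $\varepsilon$ is small.

This pair is $C^1$ and piecewise smooth, and only its second $t$-derivatives jump. The tensor $\Ric_\infty$ is affine in these derivatives, with continuous coefficients. Hence mollifying in $t$ near the seam at a sufficiently small scale preserves positivity. The construction commutes with any symmetry of the data.
\end{proof}

\end{document}
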